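\documentclass[11pt, a4paper, oneside, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsfonts, amsthm, amssymb, enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\title[Periodic polygonal billiards]{Ergodicity and recurrence of generic periodic polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

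\begin{document}

\begin{abstract}
We prove that the billiard flow in a Baire generic polygon which is periodic in one direction is ergodic on its whole phase space. This is the infinite-measure counterpart of the theorem of Kerckhoff, Masur and Smillie. For a dense set of rational angles, we show that almost every such polygon is ergodic in almost every direction. We also prove that the billiard in the plane with a generic doubly periodic array of polygonal obstacles is recurrent.
\end{abstract}

\maketitle

\section{Main results}

Let $\Lambda$ be a discrete group of translations of the plane, of rank one or two. A \emph{periodic polygon} is a closed connected $\Lambda$-invariant region $P$, with $P/\Lambda$ compact, whose boundary is a locally finite disjoint union of simple broken lines. We assume that $P$ has at least one vertex and that no angle equals $\pi$.

If $\Lambda$ has rank one, we call $P$ a \emph{channel}. It lies between two \emph{walls} and has $m\ge0$ polygonal obstacles per period. A wall without vertices is called \emph{straight}. If $\Lambda$ has rank two, we call $P$ a (polygonal) \emph{Lorentz gas}. It is the complement of a periodic array with $m\geq 1$ obstacles per period. No convexity is assumed.

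The generators of $\Lambda$ and the lines carrying the edges can be perturbed freely, except that a straight wall stays parallel to $\Lambda$. This turns the set $\mathcal P_1$ of channels and the set $\mathcal P_2$ of Lorentz gases into manifolds, with the number of vertices of each wall and obstacle constant on every connected component. The billiard flow on $P\times S^1$ preserves the Liouville measure, which is infinite.

\begin{theorem}\label{thm:ergodic}
The channels $P$ whose billiard flow is ergodic on $P\times S^1$ form a residual subset of $\mathcal P_1$.
\end{theorem}

For bounded polygons this is the theorem of Kerckhoff, Masur and Smillie \cite{KMS}. To our knowledge, no ergodic periodic polygon was known. Conze and Gutkin \cite{CG} gave criteria for the recurrence of channels. M\'alaga Sabogal and Troubetzkoy \cite{MT} proved ergodicity in almost every direction for generic \emph{aperiodic} wind-tree tables. Those can be approximated by bounded tables, which is impossible for a periodic polygon.

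The proof in \cite{KMS} rests on the fact that a bounded rational polygon is ergodic in almost every direction. For periodic polygons this fails. Fr\k{a}czek and Ulcigrai \cite{FU} showed that the strip with periodic barriers and the periodic wind-tree model are typically \emph{not} ergodic in almost every direction (see also \cite{FH}). Ergodicity in almost every direction has been obtained for some special periodic translation surfaces \cite{HW,RT,FS}. We deduce Theorem \ref{thm:ergodic} from the fact that it holds for a dense set of rational channels.

We say that $P$ is \emph{$k$-rational} if the directions of its edges lie in $\frac{\pi}{k}\Z$. We then write $\pi a_1/k,\dots,\pi a_n/k$ for the angles of $P/\Lambda$. A trajectory in $P$ takes its directions in one orbit of the dihedral group $G$ of order $2k$, and the \emph{flow in direction $\theta$} is the restriction of the billiard flow to $P\times G\theta$. Once the directions of the edges are fixed, the remaining parameters (the offsets of the lines and the generators of $\Lambda$) range over an open subset of a vector space, which we equip with the Lebesgue measure.

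\begin{theorem}\label{thm:rational}
Let $k\ge5$ be a prime and fix the edge directions of a $k$-rational channel. Assume that some even number occurs an odd number of times among $a_1,\dots,a_n$, and that either a wall is straight or $\gcd(a_1-k,\dots,a_n-k)=1$. Then, for almost every channel with these edge directions, the flow in almost every direction is ergodic.
\end{theorem}

The simplest example has a straight horizontal floor and a sawtooth ceiling with edges in the directions $\pi/5$ and $-2\pi/5$.

The flow in a given direction has a Poincar\'e map of the form $T_f(y,\ell)=(Ty,\ell+f(y))$, where $T$ is an interval exchange transformation (IET) and $f$ is an integer-valued cocycle. Berk, Trujillo and Wu \cite{BTW} proved the ergodicity of real skew products with a linear cocycle over all ergodic symmetric IETs. There the symmetry keeps the Birkhoff sums bounded on suitable towers, and the slope of the cocycle produces essential values. In \cite{CR,ABT} a similar role is played by jumps of the cocycle placed away from the discontinuities of $T$. A billiard provides neither mechanism: $f$ is constant on the exchanged intervals, and its Birkhoff sums grow like a power of time. In Section \ref{sc:criterion} we therefore replace essential values by an estimate on the entropy of the Birkhoff sums.

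That estimate needs the renormalization orbit of $T$ to equidistribute in a whole stratum, whereas billiards form a null set there. The other main step is thus to find the $GL_2^+(\R)$-orbit closures of the surfaces obtained by unfolding periodic polygons (Proposition \ref{prop:primitive}). For $k$ as in Theorem \ref{thm:rational} they are components of strata. For suitable $k=2^j$ they are loci of double covers, and this gives our last result.

\begin{theorem}\label{thm:recurrent}
The Lorentz gases whose billiard flow is recurrent (that is, conservative) form a residual subset of $\mathcal P_2$.
\end{theorem}

Recurrence was proved for rectangular obstacles by Avila and Hubert \cite{AH}, whose criterion we use, and for related models in \cite{FH}. We make no claim about the ergodicity of Lorentz gases. As in \cite{KMS}, Theorems \ref{thm:ergodic} and \ref{thm:recurrent} concern Baire category and not Lebesgue measure.

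\section{Translation surfaces and interval exchange transformations}

\subsection{Notations and basic properties}
Let $M=(M,\omega)$ be a compact translation surface of genus $g$ with set of zeros $\Sigma$, and let $p:H^1(M,\Sigma)\to H^1(M)$ be the natural map. We write $g_t=\operatorname{diag}(e^t,e^{-t})$, $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, and $r_\theta$ for the rotation. We denote by $H_0(M)\subseteq H^1(M,\R)$ the symplectic complement of the tautological plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. We will use the following known results.

\begin{theorem}\label{thm:known}
Let $\M$ be the $GL_2^+(\R)$-orbit closure of $M$.
\begin{enumerate}[(i)]
\item\label{it:EMM} \textup{\cite{EM,EMM}} There are countably many orbit closures. In period coordinates, $\M$ is locally a finite union of linear subspaces defined over $\R$. The point $M$ is smooth, meaning that only one of them passes through it. We write this subspace as $V_\C$, with $V\subseteq H^1(M,\Sigma;\R)$.
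\item\label{it:simple} \textup{\cite{AEM,Wfield}} The space $p(V)$ is symplectic, and the monodromy of $\M$ acts irreducibly on it.
\item\label{it:cyl} \textup{\cite{Wcyl}} At a smooth point of $\M$, call two cylinders equivalent if their core curves define proportional functionals on $V$. If the cylinders of an equivalence class have heights $h_i$ and coherently oriented core curves $\gamma_i$, then $\sum h_i\gamma_i^*\in V$, where $*$ denotes the Poincar\'e dual.
\item\label{it:AW} \textup{\cite{AW}} If $\dim p(V)\ge g+2$, then $\M$ is a component of a stratum or consists of holonomy double covers of quadratic differentials.
\item\label{it:CE} \textup{\cite{CE}} If $M$ has area one, then for a.e.\ $\theta$ the forward $g_t$-orbit of $r_\theta M$ equidistributes for the affine measure of $\M$, and it is Oseledets regular for the Kontsevich--Zorich cocycle, with the exponents of this measure. Equivalently, this holds for $u_sM$ for a.e.\ $s$.
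\end{enumerate}
\end{theorem}

In the rest of this section and in Section \ref{sc:criterion}, surfaces have area one and belong to a fixed component $\mathcal H$ of a stratum of genus $g\ge3$, with Masur--Veech measure $\mu$. The exponents of $\mu$ are $\pm\theta_i$, where $1=\theta_1>\theta_2>\dots>\theta_g>0$ \cite{Fo,AV}. Those on $H_0$ are $\pm\theta_2,\dots,\pm\theta_g$. Growth is measured with the Hodge norm, whose logarithmic derivative along $g_t$ is continuous and bounded \cite{Fo}. For lines, the next lemma also appears in \cite{Fou}.

\begin{lemma}\label{lem:growth}
Assume that $M$ has dense orbit in $\mathcal H$, and let $U\subseteq H_0(M)$ be a line or a plane. For a.e.\ $s$, the volume in $U$ grows along $g_tu_sM$ with exponent $\theta_2$ or $\theta_2+\theta_3$, respectively.
\end{lemma}

\begin{proof}
If $U$ is a line, let $\mathcal V=H_0$. If $U$ is a plane, let $\mathcal V$ be the invariant complement in $\bigwedge^2H_0$ of the symplectic bivector. This bivector is not decomposable, since $g\ge3$. Hence the volume element of $U$ has a non-zero component $v$ in $\mathcal V$. The claimed exponent $\vartheta$ is the top exponent of both $\mathcal V$ and $\bigwedge^{\dim U}H_0$, so it is enough to show that $v$ has exponent $\vartheta$.

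The algebraic hull of $H_0$ is the full symplectic group \cite[Theorem 1.2]{EFW}, so $\mathcal V$ has no non-trivial measurable $SL_2(\R)$-invariant subbundle. By \cite[Theorem 1.3]{BEW}, every probability measure on $\PP(\mathcal V)$ which projects to $\mu$ and is invariant under all $g_t$ and $u_s$ is then carried by the top Oseledets space. Given a bounded interval $J$, consider the distribution of $g_tu_s(M,\R v)$ for $(t,s)$ uniform in $[0,t_0]\times J$. By Theorem \ref{thm:known}\eqref{it:CE}, its limit points as $t_0\to\infty$ are measures of this kind. Integrating the logarithmic derivative of the norm, we find that the exponent of $v$ has average $\vartheta$ over $s\in J$. Since it is at most $\vartheta$ for a.e.\ $s$, it equals $\vartheta$ almost everywhere.
\end{proof}

\subsection{Induced IETs}
We refer to \cite{Ve,AGY} for the Rauzy--Veech induction. Fix a permutation of an alphabet $\A$ whose suspensions lie in $\mathcal H$. A length vector $\lambda$ and a suspension vector $\tau$ define a surface made of rectangles of heights $h_\alpha$ over the intervals $I_\alpha\subseteq I$ exchanged by an IET $T$. The vector $h$ depends linearly on $\tau$.

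The closed curves crossing one rectangle each generate $H_1(M,\Z)$. Evaluation on them identifies $H^1(M,\R)$ with a rational subspace $H\subseteq\R^\A$, the group $H^1(M,\Z)$ with $\Gamma:=H\cap\Z^\A$, and $H_0(M)$ with $H\cap\lambda^\perp\cap\tau^\perp$. For $\xi\in\Gamma$, the vertical flow on the $\Z$-cover defined by $\xi$ has the Poincar\'e map
\[
T_\xi:I\times\Z\to I\times\Z,\qquad T_\xi(y,\ell)=(Ty,\ell+\xi_\alpha)\quad\text{for }y\in I_\alpha .
\]

A Rauzy path assigns to each $\beta\in\A$ a word, namely the itinerary of the $\beta$-th induced interval until its first return. The entry $B_{\beta\alpha}$ of the matrix of the path is the number of occurrences of $\alpha$ in this word. To each occurrence we attach a \emph{digit}, the vector in $\Z^\A$ which counts the letters preceding it. These digits form a set $\D(\beta,\alpha)$ with $B_{\beta\alpha}$ elements.

We use an acceleration of the induction,
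\[
S(\lambda,\tau)=\big(e^{r}(B^T)^{-1}\lambda,\ e^{-r}(B^T)^{-1}\tau\big),
\]
defined almost everywhere on a set
\[
\Omega=\{(\lambda,\tau)\mid\lambda\in\Delta,\ \tau\in\Theta,\ \langle\lambda,h\rangle=1\},
\]
where $\Delta$ is an open subsimplex of the unit simplex and $\Theta$ is an open cone. For $x\in\Omega$ we write
\[
x_n=S^nx=(\lambda_n,\tau_n),\quad r_n=r(x_n),\quad t_n=r_0+\dots+r_{n-1},\quad B_{m,n}=B(x_{n-1})\cdots B(x_m),
\]
and $w_n=B_{0,n}w$ for $w\in H$. The surface $x_n$ is the image of the surface $x$ under $g_{t_n}$, and $B_{0,n}|_H$ is the Kontsevich--Zorich cocycle. Norms on $\R^\A$ are Euclidean, and $C$ denotes constants which depend only on $S$.

\begin{lemma}\label{lem:section}
One can choose $\Omega$ and $S$ so that the following holds.
\begin{enumerate}[(a)]
\item\label{it:bounds} The set $\Omega$ is relatively compact in $\mathcal H$, and on it the coordinates of $\lambda$ and $h$ lie in $[C^{-1},C]$. Moreover, $r\ge1$, $\|B^{-1}\|\le e^{Cr}$, and for $m<n$ the entries of $e^{t_m-t_n}B_{m,n}$ lie in $[C^{-1},C]$.
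\item\label{it:markov} The Rauzy path from $x$ to $x_n$ depends only on $\lambda$. Its level sets, called $n$-cylinders, are open, and $\lambda\mapsto\lambda_n$ maps each of them projectively onto $\Delta$. The backward paths depend only on the direction of $\tau$.
\item\label{it:measure} The map $S$ preserves a probability measure $\nu$ whose density with respect to the product of the Lebesgue measures on $\Delta$ and $\PP\Theta$ lies in $[C^{-1},C]$. All powers of $S$ are ergodic, and $\bar r:=\int r\,d\nu<\infty$.
\item\label{it:digits} There is a basis of $\Z^\A$ contained in $\D(\beta,\alpha)-\D(\beta,\alpha)$ for all $\alpha,\beta$ and all branches of $S$.
\item\label{it:entropy} The function $b:=\log\min_{\alpha,\beta}B_{\beta\alpha}$ satisfies $\int b\,d\nu>\chi:=\theta_2\bar r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an IET without connections. The orbit of its left endpoint visits all exchanged intervals. So, for a long initial part $\gamma'$ of its Rauzy path, all the words share a prefix which contains every letter. Extend $\gamma'$ to a loop $\gamma$ which is strongly positive in the sense of \cite{AGY} and whose matrix has all entries at least $2$. Let $\Omega$ consist of the points whose forward path begins with $\gamma$ and whose backward path ends with $\gamma$, and let $S$ be a large power of the first return map.

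Every branch of $S$ begins and ends with disjoint copies of $\gamma$. This gives the bounds on the entries in (\ref{it:bounds}), with a constant independent of the power. Hence $b\ge r-\log C$, and (\ref{it:entropy}) holds when the power is large. The remaining assertions in (\ref{it:bounds})--(\ref{it:measure}) are the standard properties of this section, whose return map is the natural extension of a full-branch map with bounded distortion \cite[Section 4]{AGY}.

Finally, each word of a branch is a concatenation of words of $\gamma'$, in which each word of $\gamma'$ occurs at least twice, and so at least once before the last position. Compare the first occurrences of $\alpha$ in two consecutive words of $\gamma'$. Their digits differ by the letter count of the first word. Thus (\ref{it:digits}) holds for the rows of the matrix of $\gamma'$.
\end{proof}

We call $x\in\Omega$ \emph{generic} if $(x_n)$ equidistributes for $\nu$ and $t_n/n\to\bar r$. The section $\Omega$ lies in a finite cover of $\mathcal H$ on which the lift of $\mu$ is ergodic \cite{Ve}. Together with (\ref{it:measure}), this shows that $x$ is generic whenever it has no vertical saddle connection and its $g_t$-orbit equidistributes for $\mu$.

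For generic $x$ the sequence $(r_n)$ is uniformly integrable. That is, there is a function $\varpi$ with $\varpi(\eps)\to0$ as $\eps\to0$ such that, for every $\eps>0$ and all large $N$,
\begin{equation}\label{eq:UI}
\sum_{n\in F}r_n\le\varpi(\eps)N\qquad\text{whenever }F\subseteq[0,2N]\text{ and }\#F\le\eps N .
\end{equation}
In particular, equidistribution applies to almost everywhere continuous functions bounded by $Ct_L$, for any fixed $L$.

The top Oseledets line of $B|_H$ is $\R h$. Let $E(x)$ be a unit vector in the second one, whose exponent is $\chi$. Since $\langle\lambda,w\rangle=e^{-t_n}\langle\lambda_n,w_n\rangle$, we have $E(x)\perp\lambda$. The plane spanned by $h$ and $E(x)$ is determined by the backward path, so it depends only on the direction of $\tau$.

\begin{lemma}\label{lem:align}
Let $x$ be generic and let $w\in H\cap\lambda^\perp$ satisfy $\frac1n\log\|w_n\|\to\chi$. Then $(x_n,\R w_n)$ equidistributes for the image of $\nu$ under $x\mapsto(x,\R E(x))$.
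\end{lemma}

\begin{proof}
A limit of the empirical measures is an invariant measure on the bundle $\PP(H\cap\lambda^\perp)$ which projects to $\nu$. By \eqref{eq:UI}, it gives the integral $\chi$ to the function $(x,\R v)\mapsto\log(\|B(x)v\|/\|v\|)$. Each of its ergodic components is carried by one Oseledets line, and $\chi$ is the largest exponent on $H\cap\lambda^\perp$. So almost all of them are carried by $\R E$.
\end{proof}

\subsection{Birkhoff sums and independent digits}\label{sc:digits}
Fix $x\in\Omega$ and let $z$ be a uniformly distributed point of the corresponding surface. For each $n\geq0$ the surface is a union of rectangles over the intervals $I^{(n)}_\alpha\subseteq I^{(n)}$ of the $n$-th induced map. Let $\alpha_n$ be the label of the rectangle containing $z$, and let $y_n\in I^{(n)}_{\alpha_n}$ be the point of its base below $z$. The vertical segment from $y_{n+1}$ to $y_n$ determines a digit $d_n\in\D(\alpha_{n+1},\alpha_n)$ of the branch at $x_n$.

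The area of the set of points with prescribed $\alpha_m,\dots,\alpha_N$ and $d_m,\dots,d_{N-1}$ is the width of the rectangle $\alpha_N$ of level $N$ times the height of the rectangle $\alpha_m$ of level $m$. It does not depend on the digits. Therefore, \emph{given the sequence $\boldsymbol\alpha=(\alpha_n)$, the digits are independent and uniformly distributed}. Likewise, given $\alpha_m,\dots,\alpha_N$, the point $y_N$ is independent of $d_m,\dots,d_{N-1}$. The process $(\alpha_n,d_n)_{n\ge m}$ has the same law as the process attached to $x_m$.

For $w\in H$ we put
\[
X_{m,N}(w)=\sum_{m\le n<N}\langle d_n,w_n\rangle .
\]
This is the Birkhoff sum of the step function $w$ along the $T$-orbit from $y_N$ to $y_m$.

\section{Rational periodic polygons}\label{sc:polygons}

\subsection{Notations and basic properties}
Let $P$ be a $k$-rational periodic polygon with $k\ge3$, which has $n$ vertices and $m$ obstacles per period. Throughout this section we assume that
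\begin{equation}\label{eq:admissible}
\gcd(a_1-k,\dots,a_n-k)=1,\quad\text{or $k$ is prime and $P$ has a straight wall.}
\end{equation}
The linear parts of the reflections in the edges then generate $G$. Gluing the $2k$ images of $P/\Lambda$ under $G$ along their edges gives a compact translation surface $M_P=(M,\omega)$, the \emph{unfolding}. Gluing the images of $P$ gives a $\Lambda$-cover of $M_P$, whose directional flows are the directional billiard flows in $P$.

Let $\zeta=e^{2\pi i/k}$. The group $G$ acts on $M$, and it contains a rotation $R$ and a reflection $\iota$ with $R^*\omega=\zeta\omega$ and $\iota^*\omega=\bar\omega$. The classes in $H^1(M,\Z)$ defining the cover will be called the \emph{displacement classes}. They are pulled back from $P/\Lambda$, so they are $R$-invariant and hence lie in $H_0(M)$. They are primitive, because $P$ is connected.

The quotient $M/R$ is the double of $P/\Lambda$ and has genus $m+1$. The $k$-differential $\omega^k$ descends to it, with singularities of orders $a_j-k$ at the vertices, and $M$ is its canonical cyclic cover. The $j$-th vertex has $\gcd(a_j,k)<k$ preimages in $M$, each of cone angle $2\pi a_j/\gcd(a_j,k)$ and each fixed by a non-trivial power of $R$. It follows that the $\zeta$-eigenspace $H_\zeta$ of $R^*$ is the same in absolute and in relative cohomology. Its dimension is minus the Euler characteristic of the double punctured at the vertices:
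\begin{equation}\label{eq:dim}
\dim_\C H_\zeta=n+2m .
\end{equation}
The class $[\omega]\in H_\zeta$ is a local coordinate on the stratum of $k$-differentials with these orders \cite{BCGGM}.

\subsection{Orbit closures of unfoldings}
Unfoldings of triangles with dense orbit were found by Mirzakhani and Wright \cite{MW}, using the eigenspaces of $R$. Aygun \cite{Ay} used Theorem \ref{thm:known}\eqref{it:AW} to study covers of generic $k$-differentials for $k$ prime. Periodic polygons are in general not generic in their stratum, because the boundary of each obstacle has to close up. We first show that the orbit closure does not see this constraint.

\begin{lemma}\label{lem:eigenspace}
For almost every $P$ with the given edge directions, the tangent space $V$ to the orbit closure $\M$ of $M_P$ is $R$-invariant and $H_\zeta\subseteq V_\C$. Moreover, $\M$ contains the canonical covers of all $k$-differentials in the connected component of the stratum containing $M_P/R$.
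\end{lemma}

\begin{proof}
The map $R$ identifies $M_P$ with $r_{2\pi/k}M_P$, so it preserves $V$. The class $[\omega]$ depends linearly on the offsets and on the generators of $\Lambda$. The kernel of this linear map consists of the translations of the whole polygon. Let $U$ be its image. There are countably many orbit closures, so $U\subseteq V_\C$ for almost every $P$.

The elements of $U$ satisfy $\iota^*w=\bar w$. Hence the complex span $U_\C$ has complex dimension $\dim_\R U$, and the non-degenerate Hermitian form $\frac i2\int w\wedge\overline{w'}$ on $H_\zeta$ is real on $U$. The associated quadratic form on $U$ is $2k$ times the area of $P/\Lambda$. Let $U_0\subseteq U$ be the subspace obtained by translating the obstacles. These deformations preserve the area, so $U_0$ is orthogonal to $U$. Counting parameters gives
\[
(\dim U,\dim U_0)=\begin{cases}
(n,\ 2m)&\text{for a channel with at most one straight wall},\\
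(n+1,\ 2m-1)&\text{for a channel with two straight walls},\\
(n+2,\ 2m-2)&\text{for a Lorentz gas}.
\end{cases}
\]
In each case the sum is \eqref{eq:dim}. Thus the orthogonal complement of $U_\C$ in $H_\zeta$ is the span of $U_0$, and it is contained in $U_\C$.

Put $W=V_\C\cap H_\zeta$. It is non-degenerate, since $p(V)$ is symplectic and the eigenspaces of $R^*$ are mutually orthogonal. On the other hand, inside $H_\zeta$ we have $W^\perp\subseteq U_\C^\perp\subseteq U_\C\subseteq W$. So $W^\perp=0$ and $W=H_\zeta$.

The $k$-differentials whose cover lies in $\M$ form a closed set, which is locally a finite union of linear subspaces. We have shown that it contains a neighborhood of $M_P/R$. It therefore contains the whole component.
\end{proof}

Walls and obstacles may be interlocked. The next lemma lets us pull them apart through $k$-differentials which do not come from polygons.

\begin{lemma}\label{lem:connected}
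Let $g_0\ge1$ and $n\ge2g_0+1$, and let $m_1,\dots,m_n$ be non-zero integers with greatest common divisor $1$ and sum $k(2g_0-2)$. Then the stratum of $k$-differentials of genus $g_0$ with singularities of orders $m_1,\dots,m_n$ is connected.
\end{lemma}

\begin{proof}
For a curve $X$ of genus $g_0$, consider
\[
f:X^n\to\operatorname{Pic}^{k(2g_0-2)}(X),\qquad f(z_1,\dots,z_n)=\mathcal O\Big(\sum m_jz_j\Big).
\]
A point is critical if and only if a non-zero holomorphic $1$-form vanishes at all the $z_j$. So the critical set has dimension at most $g_0-1$, and it contains no point with distinct coordinates. In particular, $f$ is surjective.

The finite map in the Stein factorization of $f$ is unramified. Otherwise, by purity of the branch locus, $f$ would be critical along a divisor. Since the $m_j$ are coprime, $f$ is onto on fundamental groups, so this finite map is an isomorphism. Hence the fibers of $f$ are connected.

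The fiber over $K_X^{k}$ is a local complete intersection of dimension $n-g_0$, smooth outside a subset of codimension at least $n-2g_0+1\ge2$. It is thus normal and, being connected, irreducible. Its subset of points with distinct coordinates is therefore connected or empty. So the map from the stratum to the moduli space of curves has connected fibers. It is a smooth algebraic map, since $f$ is a submersion at points with distinct coordinates. Hence it is open, and its image is Zariski open and connected. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:primitive}
For almost every $P$ with the given edge directions, the space $p(V)$ is defined over $\Q$, and $V_\C$ contains the eigenspaces of $R^*$ for all primitive $k$-th roots of unity.
\end{proposition}

\begin{proof}
The second assertion follows from the first and Lemma \ref{lem:eigenspace} by Galois conjugation. The first is a property of the orbit closure $\M$ alone.

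A \emph{corridor} is a line in the interior of $P$ which is invariant under a non-zero element of $\Lambda$. We claim that there is a polygon $P'$ with a corridor and with the same edge directions, whose $k$-differential lies in the same component as that of $P$.
\begin{itemize}
\item If $P$ has a straight wall, take $P'=P$.
\item If $P$ has no straight wall and $n\ge2m+3$, the stratum is connected by Lemma \ref{lem:connected}. We obtain $P'$ by placing the walls and obstacles far from each other, enlarging $\Lambda$ in the case of a Lorentz gas.
\item A channel without straight walls has $n\ge3m+4$. So the remaining case is a Lorentz gas with $3m\le n\le2m+2$. Its obstacles have at most four vertices and are star-shaped, and we shrink them continuously.
\end{itemize}
Corridors persist under small perturbations, so we may assume that Lemma \ref{lem:eigenspace} and the inclusion $U\subseteq V_\C$ from its proof apply to both $P$ and $P'$. Then each of $M_P$ and $M_{P'}$ lies in the orbit closure of the other. We may thus assume that $P$ has a corridor.

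The corridor gives $2k$ disjoint closed geodesics $c_\rho$, $\rho\in G$, in $M$. Cut $P$ along the corridor and its translates, and insert strips of small width $s>0$. The new polygon has the same edge directions. Its unfolding $M_s$ is obtained from $M$ by inserting a cylinder of height $s$ along each $c_\rho$. It is a smooth point of $\M$ with tangent space $V$, and its period class is $[\omega]+sw$ with $w\in V_\C$.

If $\gamma$ is a closed geodesic of $M$ or of $M_s$, then $w(\gamma)$ is a sum of unit vectors, one for each crossing of some $c_\rho$. Each of them has positive scalar product with the direction of $\gamma$. So $w(\gamma)=0$ if and only if $\gamma$ crosses no $c_\rho$.

Consider the equivalence class of the cylinder containing $c_{\mathrm{id}}$. Since $w(c_{\mathrm{id}})=0$, no cylinder of this class crosses any $c_\rho$, either in $M$ or in $M_s$. Hence the class has the same core curves $\gamma_i$ in both surfaces. The heights are $h_i$ in $M$ and $h_i+sn_i$ in $M_s$, where $n_i$ is the number of geodesics $c_\rho$ in the $i$-th cylinder. Applying Theorem \ref{thm:known}\eqref{it:cyl} to both surfaces and subtracting, we get $\sum n_i\gamma_i^*\in V$.

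The cycle $\sum n_i\gamma_i$ has non-zero period, so $p(V)$ contains a non-zero integer vector. By Theorem \ref{thm:known}\eqref{it:simple}, the images of this vector under the monodromy span $p(V)$, which is therefore rational.
\end{proof}

\begin{corollary}\label{cor:dense}
Under the assumptions of Theorem \ref{thm:rational}, for almost every $P$ the surface $M_P$ has genus at least $5$ and dense orbit in a component of a stratum.
\end{corollary}

\begin{proof}
Since $k$ is prime, Proposition \ref{prop:primitive} gives $\dim p(V)\ge2g-2(m+1)$. As $n\ge2$, the Riemann--Hurwitz formula gives
\[
g=km+\tfrac12n(k-1)+1\ge5m+5 .
\]
So $\dim p(V)\ge g+2$. By Theorem \ref{thm:known}\eqref{it:AW}, it remains to exclude a holomorphic involution $J$ with $J^*\omega=-\omega$. Let $a$ be an even number occurring an odd number of times among the $a_j$. Such an involution would fix a zero of order $a-1$. In a coordinate around this zero in which $J(z)=-z$, it multiplies the leading term $z^{a-1}dz$ by $(-1)^a=1$, a contradiction.
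\end{proof}

\begin{corollary}\label{cor:double}
Fix the edge directions of a $k$-rational Lorentz gas satisfying \eqref{eq:admissible}, where $k$ is a power of $2$. Assume that $4$ divides $a_1$ and that no $a_j$ divides $k$. Then, for almost every $P$, the displacement classes are symplectically orthogonal to $p(V)$, and some smooth point of $\M$ has a cylinder whose core curve $\gamma$ satisfies $p(\gamma^*)\in p(V)$.
\end{corollary}

\begin{proof}
Let $J=R^{k/2}$. Every non-trivial subgroup of $\langle R\rangle$ contains $J$. So the fixed points of $J$ are the preimages of the vertices, and these are exactly the zeros of $\omega$. The quadratic differential on $M/J$ has no poles, and its zeros have the odd orders $a_j/\gcd(a_j,k)-2\geq1$. There are at least six zeros, and at least four of them have the same order. Strata of quadratic differentials with more than four singularities are connected \cite{La,CM}. Let $\mathcal Q$ be the locus of holonomy double covers of the surfaces in this stratum.

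The locus $\mathcal Q$ is closed and invariant, so $\M\subseteq\mathcal Q$. Its tangent space is the $(-1)$-eigenspace of $J^*$, which is the sum of the eigenspaces of $R^*$ for the primitive $k$-th roots of unity. By Proposition \ref{prop:primitive}, $\M=\mathcal Q$. The displacement classes are $J$-invariant, and hence orthogonal to $p(V)$.

Split the zeros into two groups, the first consisting of two zeros of equal order. The sums of the orders in the groups have the form $4g_1-2$ and $4g_2-2$, with $g_1,g_2\ge1$. For $i=1,2$, take a ribbon graph of genus $g_i$ with one vertex and one face. Splitting a vertex by inserting an edge preserves the number of faces. In this way we obtain a one-face graph with a vertex of valence $\kappa+2$ for each zero of order $\kappa$ in the $i$-th group.

Give the two graphs the same total length and glue a flat cylinder between them. The resulting surface lies in our stratum, and the core curve of the cylinder separates it. A lift $\gamma$ of this curve to the double cover satisfies $J_*\gamma=-\gamma$ in absolute homology, so $p(\gamma^*)\in p(V)$. The cylinder persists under small deformations, so we can move to a smooth point.
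\end{proof}

\section{An entropy criterion for ergodicity}\label{sc:criterion}

We return to the notation of Section 2. The following criterion concerns a single skew product. Its last hypothesis is of the type used in Veech's criterion for weak mixing (see \cite{AF}).

\begin{proposition}\label{prop:criterion}
Let $x\in\Omega$ be generic and let $\xi\in\Gamma\cap\lambda^\perp$ satisfy $\frac1n\log\|\xi_n\|\to\chi$. Assume that
\begin{equation}\label{eq:veech}
\liminf_{N\to\infty}\frac1N\sum_{n<N}\dist(t\xi_n,\Z^\A)>0\qquad\text{for every }t\in\R\setminus\Z .
\end{equation}
Then $T_\xi$ is ergodic.
\end{proposition}

We will show that the Birkhoff sums have almost maximal entropy even after a fraction of the digits is removed. Changing one of the removed digits then hardly affects their distribution. The removal of digits is inspired by Shmerkin \cite{Sh}, the summation over scales by Hochman and Shmerkin \cite{HS}, and the proof of Lemma \ref{lem:stationary} is a transversality argument in the manner of Marstrand's projection theorem.

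\subsection{Entropy of Birkhoff sums}
We write $\mathsf H$ for Shannon entropy, $\mathsf I$ for mutual information and $\Ent$ for differential entropy. All three are \emph{conditioned on $\boldsymbol\alpha$}, so the digits can be treated as independent. If $A,A',A''$ are independent and bounded and $A$ has a bounded density, then
\begin{equation}\label{eq:KV}
0\le\Ent(A+A'+A'')-\Ent(A+A'')\le\Ent(A+A')-\Ent(A).
\end{equation}
This is the inequality of Kaimanovich and Vershik \cite{KV}. It says that $A+A'+A''$ carries no more information about $A'$ than $A+A'$ does.

Using Lemma \ref{lem:section}(\ref{it:entropy}), fix an integer $Q$ with $(1-1/Q)\int b\,d\nu>\chi$. For $w\ne0$, let $Z_n$ be uniform on $[-\|w_n\|,\|w_n\|]$, these variables being independent of each other and of $z$. For $L$ a multiple of $Q$, put
\[
X'=\sum_{0\le n<L,\ Q\nmid n}\langle d_n,w_n\rangle,\qquad
\delta_L(x,w)=\Ent(X_{0,L}(w)+Z_0+Z_L)-\Ent(X'+Z_0).
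\]
The function $\delta_L$ depends only on $x$ and $\R w$, and it is continuous over each $L$-cylinder. All the summands are at most $Ce^{t_L}\|w\|$ in absolute value, so $0\le\delta_L\le Ct_L$.

\begin{lemma}\label{lem:stationary}
We have $\int\delta_L(x,E(x))\,d\nu(x)=o(L)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $x$ have law $\nu$ and let $w=E(x)$. Almost surely, $|X_{0,L}(w)+Z_0+Z_L|\le e^{\chi L+o(L)}$ uniformly in $z$. Since $t_L/L$ is uniformly integrable, the first term of $\delta_L$ has integral at most $\chi L+o(L)$.

For the second term, let $\tilde d_n=d_n$ if $Q\mid n$, and otherwise let $\tilde d_n$ be an independent copy of $d_n$ given $\boldsymbol\alpha$. Let $\tilde X'$ be the corresponding sum, and put
\[
q=\PP\big(|\tilde X'-X'|\le2\ \big|\ x,z\big).
\]
The conditional density of $X'+Z_0$, evaluated at $X'+Z_0$, is at most $q$. So the second term has integral at least $\E(-\log q)$. As $q\le1$, it is enough to show that for every $\eps>0$, with probability tending to $1$,
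\begin{equation}\label{eq:q}
q\le2e^{-\chi L+4\eps L}.
\end{equation}

For $1\le n\le L$, let $\hat h_n$ be the unit vector in the direction of the height vector of $x_n$, and put
\[
v_n=\sum_{j<n}(B_{j,n}^T)^{-1}(\tilde d_j-d_j).
\]
Let $q_n$ be the conditional probability, given $x$ and $z$, of the event
\begin{equation}\label{eq:event}
|\langle v_n,\hat h_n\rangle|\ge e^{-\eps L}\quad\text{and}\quad|\langle v_n,E(x_n)\rangle|\le e^{-\chi n+\eps L}.
\end{equation}
We claim that
\begin{equation}\label{eq:transversality}
\E q_n\le Ce^{-\chi n+2\eps L}.
\end{equation}

The point $x_n$ has law $\nu$. Condition on the direction of $\tau_n$. This fixes the branches at $x_0,\dots,x_{n-1}$, the vector $\hat h_n$, and the plane spanned by $\hat h_n$ and $E(x_n)$. By the area formula of Section \ref{sc:digits} and Lemma \ref{lem:section}(\ref{it:bounds}), the probability of each value of $v_n$ varies only by a bounded factor with $\lambda_n$. So it suffices to estimate the Lebesgue measure of the $\lambda_n\in\Delta$ satisfying \eqref{eq:event} for a fixed vector $v_n$.

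Let $f$ be a unit vector of the plane orthogonal to $\hat h_n$. Since $E(x_n)\perp\lambda_n$, the vector $E(x_n)$ is proportional to $f-\sigma\hat h_n$, where
\[
\sigma=\langle\lambda_n,f\rangle/\langle\lambda_n,\hat h_n\rangle .
\]
The map $\lambda_n\mapsto\lambda_n/\langle\lambda_n,\hat h_n\rangle$ is uniformly bi-Lipschitz from $\Delta$ onto a bounded subset of an affine hyperplane, on which $\sigma$ is an orthonormal coordinate. Hence $\sigma$ is bounded and has bounded density. The event \eqref{eq:event} confines $\sigma$ to an interval of length $Ce^{-\chi n+2\eps L}$, which proves \eqref{eq:transversality}.

Let $p_n$ be the conditional probability that $\tilde d_j=d_j$ for all $n\le j<L$. Each of the following holds with probability tending to $1$.
\begin{enumerate}[(1)]
\item $\sum_{n=1}^Le^{\chi n}q_n\le e^{3\eps L}$. This follows from \eqref{eq:transversality} and Markov's inequality.
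\item $p_n\le e^{-\chi(L-n)+\eps L}$ for all $0\le n\le L$. This follows from the choice of $Q$ and the ergodic theorem for $b$ under $S$ and $S^Q$.
\item $\|w_n\|\ge2e^{\chi n-\eps L}$ and $r_n\le\eps L/2$ for all $n\le L$.
\item For all $n<L$, the distance from $z$ to the top and to the bottom of its rectangle of level $n$ is at least $L^{-2}$ times the height of this rectangle. This fails with probability at most $2/L$.
\end{enumerate}

Assume (1)--(4). Suppose that $|\tilde X'-X'|\le2$ and that $n-1$ is the last index below $L$ at which the digits differ. Then $\tilde X'-X'=\langle v_n,w_n\rangle$, so (3) gives the second inequality in \eqref{eq:event}. In the surface $x_n$, replacing the digits $d_j$ by $\tilde d_j$ moves $z$ vertically by the scalar product of $v_n$ with the height vector. As $\tilde d_{n-1}\ne d_{n-1}$, this motion crosses $I^{(n-1)}$. By (4), $|\langle v_n,\hat h_n\rangle|\ge C^{-1}L^{-2}e^{-r_{n-1}}$, and for large $L$ the first inequality in \eqref{eq:event} follows from (3). By independence of the digits,
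\[
q\le p_0+\sum_{n=1}^Lp_nq_n ,
\]
and (1) and (2) give \eqref{eq:q}.
\end{proof}

Let $x$ and $\xi$ be as in Proposition \ref{prop:criterion}, and fix a level $m\ge0$. Let $\mu_N$ be the law of the integer $X_{m,N}(\xi)$ given $\boldsymbol\alpha$, and for $v\in\Z$ put
\[
D_N(v)=\E\,\|\mu_N(\cdot+v)-\mu_N\|_{\ell^1}\le 2 .
\]
This is even and subadditive in $v$. It is non-increasing in $N$, because $\mu_{N+1}$ is a convolution of $\mu_N$ with a probability measure.

\begin{lemma}\label{lem:periods}
For every $u\in\Z^\A$ we have $\frac1N\sum_{n<N}D_N(\langle u,\xi_n\rangle)\to0$.
\end{lemma}

\begin{proof}
Write $X=X_{m,N}(\xi)$, and use the variables $Z_n$ attached to $w=\xi$. Fix a multiple $L$ of $Q$ and an integer $j\in[m,m+L)$. Let $j_i=j+iL$, and let $K$ be the largest index with $j_K\le N$. Let $F$ be the set of $n\in[j,j_K)$ congruent to $j$ modulo $Q$, and let $X^\flat$ be the sum $X$ with the terms indexed by $F$ removed.

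Start from $X^\flat+Z_j$ and add successively, for $i=0,\dots,K-1$, the variables
\[
Z_{j_{i+1}}+\sum_{n\in F\cap[j_i,j_{i+1})}\langle d_n,\xi_n\rangle .
\]
Before the $i$-th step, the sum already contains $Z_{j_i}$ and the other terms indexed by $[j_i,j_{i+1})$. So by \eqref{eq:KV} this step increases the entropy by at most $\delta_L(x_{j_i},\xi_{j_i})$. The final entropy is at least $\Ent(X+Z_j)$.

For an integer variable $Y$ independent of $Z_j$, the difference $\Ent(Y+Z_j)-\Ent(Z_j)$ lies between $\mathsf H(Y)-\log(2\|\xi_j\|+1)$ and $\mathsf H(Y)$. Using also the independence of the digits, we get
\[
\sum_{n\in F}\mathsf I(d_n;X)\le\mathsf I\big((d_n)_{n\in F};X\big)=\mathsf H(X)-\mathsf H(X^\flat)\le\sum_{i<K}\delta_L(x_{j_i},\xi_{j_i})+O(1),
\]
where $O(1)$ is independent of $N$. Summing over $j$ gives
\[
\frac LQ\sum_{m+L\le n<N-L}\mathsf I(d_n;X)\le\sum_{n<N}\delta_L(x_n,\xi_n)+O(1).
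\]
Each of the $2L$ omitted terms is at most $Cr_n=o(N)$. We divide by $N$, apply Lemma \ref{lem:align}, and then let $L\to\infty$ using Lemma \ref{lem:stationary}. This yields
\begin{equation}\label{eq:information}
\frac1N\sum_{m\le n<N}\mathsf I(d_n;X)\to0 .
\end{equation}

Given $\boldsymbol\alpha$, the digit $d_n$ takes at most $Ce^{r_n}$ equally likely values. The laws of $X$ given $d_n=d$ and given $d_n=d'$ are translates of each other by $\langle d-d',\xi_n\rangle$, and $\mu_N$ is an average of translates of either one. Hence the inequalities of Pinsker and Jensen give
\[
D_N(\langle u,\xi_n\rangle)\le C\sqrt{e^{r_n}\,\mathsf I(d_n;X)}
\]
for $u$ in the basis of Lemma \ref{lem:section}(\ref{it:digits}). Large values of $r_n$ have small frequency and $D_N\le2$, so \eqref{eq:information} proves the lemma for these $u$. Subadditivity gives the general case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
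Fix $m$ and consider the probability measures
\[
d\sigma_N(t)=\E\Big|\sum_{\ell\in\Z}\sqrt{\mu_N(\ell)}\,e^{2\pi i\ell t}\Big|^2dt
\]
on $\R/\Z$. Parseval's identity and the comparison between the Hellinger and $\ell^1$ distances give
\begin{equation}\label{eq:hellinger}
\tfrac14D_N(v)^2\le\int|e^{2\pi itv}-1|^2\,d\sigma_N(t)\le D_N(v).
\end{equation}
Let $\sigma$ be a limit point of $(\sigma_N)$. Since $D_N$ is non-increasing, the upper bound holds for every $N$ with $\sigma$ in place of $\sigma_N$. By Lemma \ref{lem:periods} applied to the coordinate vectors,
\[
\int\frac1N\sum_{n<N}\dist(t\xi_n,\Z^\A)^2\,d\sigma(t)\to0 .
\]
Fatou's lemma and \eqref{eq:veech} show that $\sigma$ is the Dirac mass at $0$. Then \eqref{eq:hellinger} gives $D_N(1)\to0$.

Let $\Phi$ be a bounded $T_\xi$-invariant function, and put $\Psi(y,\ell)=\Phi(y,\ell+1)-\Phi(y,\ell)$. We have $\Phi(y_m,\ell)=\Phi(y_N,\ell-X_{m,N}(\xi))$, and $y_N$ is independent of $X_{m,N}(\xi)$ given $\alpha_m,\dots,\alpha_N$. Therefore, for all $\beta\in\A$ and $\ell\in\Z$,
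\[
\big|\E\big[\mathbf 1_{\{\alpha_m=\beta\}}\Psi(y_m,\ell)\big]\big|\le\|\Phi\|_\infty D_N(1)\to0 .
\]
So $\Psi$ has zero integral over each $I^{(m)}_\beta\times\{\ell\}$. Since $\Psi$ is invariant, it also has zero integral over $J\times\{\ell\}$ for every floor $J$ of the Rokhlin towers over $I^{(m)}$. These floors partition $I$ into intervals whose lengths tend to $0$ as $m\to\infty$, so $\Psi=0$ almost everywhere. Thus $\Phi$ is a $T$-invariant function of $y$. Its Rauzy path contains a fixed positive loop infinitely often, so $T$ is uniquely ergodic \cite{Ve} and $\Phi$ is constant.
\end{proof}

\subsection{Verifying the criterion in almost every direction}
For $x=(\lambda,\tau)\in\Omega$, let $\mathcal L(x)$ be the segment of points of $\Omega$ obtained by normalizing $(\lambda+s\tau,\tau)$, $s\in\R$. We equip it with the normalized length of its $\lambda$-coordinate. Up to the flow $g_t$, it is an arc of the horocycle through $x$, and the space $H_0$ is constant along it. By Lemma \ref{lem:section}(\ref{it:bounds}) and (\ref{it:markov}), $S^n$ maps the part of $\mathcal L(x)$ lying in an $n$-cylinder onto a whole segment of the same kind, with uniformly bounded distortion.

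Put $c=\theta_3\bar r/2$. Given a non-zero $w\in H_0(x)$ and $\eta\in H\setminus\R w$, consider the measure of the set of points of $\mathcal L(x)$ at which
\[
\dist(B_{0,L}\eta,\R B_{0,L}w)\le e^{cL}\dist(\eta,\R w).
\]
Let $\psi_L(x)$ be the supremum of this measure over $w$ and $\eta$.

\begin{lemma}\label{lem:uniform}
For $\nu$-a.e.\ $x$, each $\psi_L$ is upper semicontinuous at $x$, and $\psi_L(x)\to0$.
\end{lemma}

\begin{proof}
We may restrict to orthonormal pairs $(w,\eta)$, which form a compact set. Almost every $x$ has dense orbit, and then almost every point of $\mathcal L(x)$ is generic and Oseledets regular. At such points $B_{0,L}$ is locally constant. The condition above is closed, so upper semicontinuity follows from Fatou's lemma.

Let $(w^L,\eta^L)$ be orthonormal pairs converging to $(w,\eta)$ along a sequence $L\to\infty$. At almost every point of $\mathcal L(x)$, the exponent of $w\wedge\eta$ under $g_t$ is at least $\theta_2+\theta_3$. For $\eta\in H_0$ this is Lemma \ref{lem:growth}. Otherwise the tautological component of $\eta$ has exponent $1$, and its wedge product with $w$ has exponent $1+\theta_2$. At a regular point, a lower bound on the exponent is locally uniform in the vector. The Hodge and Euclidean norms are comparable on $\Omega$, so
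\[
\|B_{0,L}w^L\wedge B_{0,L}\eta^L\|\ge e^{(\theta_2+\theta_3)\bar rL-o(L)},\qquad\|B_{0,L}w^L\|\le e^{\theta_2\bar rL+o(L)},
\]
where the second bound uses $w^L\in H_0$. The quotient of these norms is the distance in question, and it eventually exceeds $e^{cL}$. By compactness, $\psi_L(x)\to0$.
\end{proof}

The next proof follows the parameter exclusion strategy of Avila and Forni \cite{AF}, with a counting argument of Erd\H{o}s--Kahane type.

\begin{lemma}\label{lem:exclusion}
Let $x^0\in\Omega$ have dense orbit in $\mathcal H$ and let $\xi\in\Gamma\cap H_0(x^0)$ be primitive. Then the assumptions of Proposition \ref{prop:criterion} hold for almost every $x\in\mathcal L(x^0)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:known}\eqref{it:CE} and Lemma \ref{lem:growth}, almost every $x$ is generic and satisfies $\frac1n\log\|\xi_n\|\to\chi$. It remains to prove \eqref{eq:veech}.

\emph{Step 1: a bound for all sparse itineraries.} Fix a rational $\eps>0$ and an integer $L$, and let $\mathcal U$ be the interior of $\{\psi_L<\eps\}$. Given $\mathbf e=(e_0,\dots,e_{N-1})\in\Gamma^N$, define
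\[
\eta^0=e_0,\qquad\eta^{n+1}=B(x_n)\eta^n+e_{n+1}.
\]
The vector $\eta^n$ is constant on $n$-cylinders. Call an index $n<N$ \emph{slow} if $\mathcal L(x_n)$ meets $\mathcal U$ and
\[
\dist(B_{n,n+L}\eta^n,\R\xi_{n+L})<e^{cL}\dist(\eta^n,\R\xi_n).
\]
This event is determined by the $(n+L)$-cylinder of $x$, and its conditional probability given the $n$-cylinder is at most $C_0\eps$, where $C_0$ is the distortion constant. We apply Azuma's inequality in each residue class modulo $L$. It shows that more than $(C_0+1)\eps N$ indices are slow with probability at most $Le^{-\eps^2\lfloor N/L\rfloor/2}$.

Define the \emph{cost} of $\mathbf e$ as $\sum_n\log(1+\|e_n\|)$. For every $a>0$, the number of sequences of cost at most $\varrho N$ is bounded by
\[
e^{a\varrho N}\Big(\sum_{v\in\Gamma}(1+\|v\|)^{-a}\Big)^N .
\]
For $a$ large and then $\varrho>0$ small, this is at most $e^{\eps^2N/(4L)}$. By the Borel--Cantelli lemma, for almost every $x$ and all large $N$, every sequence of cost at most $\varrho N$ has at most $(C_0+1)\eps N$ slow indices. We fix $x$ for which this holds for all $\eps$ and $L$.

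\emph{Step 2: the itinerary of an exceptional $t$.} Suppose that \eqref{eq:veech} fails for some $t\notin\Z$, and restrict $N$ to a sequence along which the averages tend to $0$. Let $\eta^n$ be a point of $\Gamma$ nearest to $t\xi_n$, and put $v^n=t\xi_n-\eta^n$. The vectors $v^n$ are bounded, and they are non-zero because $\xi_n$ is primitive. Since $H$ is rational, $\|v^n\|\le C\dist(t\xi_n,\Z^\A)$.

The sequence $(\eta^n)$ arises as in Step 1 from $e_{n+1}=B(x_n)v^n-v^{n+1}$, and $\|e_{n+1}\|\le Ce^{r_n}\|v^n\|$. By \eqref{eq:UI}, its cost is $o(N)$. In particular, Step 1 applies to it, and $e_n\ne0$ for only $o(N)$ indices $n<N+L$.

Given $A\ge2$, call an index $n<N$ \emph{good} if $x_n\in\mathcal U$, the index $n$ is not slow, and
\[
\|\xi_{n+L}\|\ge e^{cL}\|\xi_n\|,\qquad\|B_{n,n+L}\|\le A,\qquad e_{n+1}=\dots=e_{n+L}=0 .
\]
For given $\eps$, choose $L$ large and then $A$ large. By Lemmas \ref{lem:uniform} and \ref{lem:align} and the inequality $c<\chi$, all but $C_1\eps N$ indices are good for large $N$, where $C_1=C_0+5$.

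\emph{Step 3: a bounded quantity which grows.} Put
\[
W_n=\log\max\big\{\|v^n\|,\ A\dist(v^n,\R\xi_n)\big\}.
\]
This sequence is bounded above. If $n$ is good, then $v^{n+L}=B_{n,n+L}v^n$, and we claim that $W_{n+L}\ge W_n+cL/2$. If the maximum in $W_n$ is the second term, this holds because $n$ is not slow. Otherwise $v^n$ is within $\|v^n\|/A$ of the line $\R\xi_n$, and
\[
\|v^{n+L}\|\ge\tfrac12e^{cL}\|v^n\|-\|v^n\|\ge e^{cL/2}\|v^n\| .
\]

For arbitrary $n$, the minimality of $\|v^n\|$ gives $\|B(x_n)^{-1}v^{n+1}\|\ge\|v^n\|$. Hence
\[
W_{n+1}\ge W_n-Cr_n-\mathbf 1_{\{e_{n+1}\ne0\}}\log A .
\]
Combining these bounds with \eqref{eq:UI}, we obtain
\[
\sum_{n<N}(W_{n+L}-W_n)\ge LN\Big((1-C_1\eps)\frac c2-C\varpi(C_1\eps)\Big)-o(N).
\]
If $\eps$ was chosen small enough, the right-hand side tends to infinity. The left-hand side telescopes and is bounded above, a contradiction.
\end{proof}

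\begin{corollary}\label{cor:covers}
Let $M$ have genus at least $3$ and dense orbit in a component of a stratum, and let $\xi\in H^1(M,\Z)\cap H_0(M)$ be primitive. Then the flow on the $\Z$-cover defined by $\xi$ is ergodic in almost every direction.
\end{corollary}

\begin{proof}
Normalize the area. The vertical flows of the surfaces $u_sM$ represent, up to a linear change of time, all the non-horizontal directions of $M$. For a.e.\ $s_0$, the $g_t$-orbit of $u_{s_0}M$ passes through a point $x^0\in\Omega$. The segment $\mathcal L(x^0)$ then corresponds to an open interval of parameters $s$ around $s_0$. By Lemma \ref{lem:exclusion} and Proposition \ref{prop:criterion}, the vertical flow on the cover of $u_sM$ is ergodic for a.e.\ $s$ in this interval. Countably many such intervals cover almost all of $\R$.
\end{proof}

\section{Proofs of main results}

Theorems \ref{thm:ergodic} and \ref{thm:recurrent} are both obtained by approximation with rational polygons, as in \cite{KMS}. We begin with two preparations which they share.

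First, we choose the approximations. Let $P$ be a periodic polygon without straight walls. It has two vertices whose angles can be changed independently by turning two edges: take one vertex on each wall, or two consecutive vertices of an obstacle. Number them $1$ and $2$. For large $k$, move all the edge directions to nearby points of $\frac\pi k\Z$. Then adjust the two edges so that $4$ divides $a_1$, and so that $|a_2-k|$ is a prime which does not divide $a_1-k$. By the prime number theorem, this changes the angles by $o(1)$ as $k\to\infty$. The resulting polygon satisfies \eqref{eq:admissible}. If $P$ has a straight wall and $k$ is prime, we only need to make $a_1$ divisible by $4$.

Second, we compare the dynamics of nearby polygons. The billiard flow is a special flow over the collision map, and we may study the latter. Record a collision by its edge in $P/\Lambda$, its relative position on the edge, its angle, and its cell in $\Lambda\cong\Z^d$. A straight wall is cut into edges of one period for this purpose. This identifies the phase spaces of nearby polygons.

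Let $K_j$ be the compact part of the phase space formed by the cells of norm at most $j$, and let $m_{P,j}$ be the invariant measure restricted to $K_j$ and normalized. Its density depends continuously on $P$. If $P'\to P$, then for almost every initial point any finite piece of orbit in $P'$ converges to the corresponding piece in $P$. It suffices to prove both theorems in a neighborhood of a given polygon, where these identifications make sense.

\begin{proof}[Proof of Theorem \ref{thm:rational}]
By Corollary \ref{cor:dense}, for almost every $P$ the unfolding has genus at least $5$ and dense orbit. The displacement class is primitive and lies in $H_0(M_P)$. So Corollary \ref{cor:covers} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
Fix $j$, a continuous function $\varphi$ on $K_j$, and $\eps>0$. Let $\mathcal O(j,\varphi,\eps)$ be the set of channels $P$ with the following property. For some $N$, a set of points of $m_{P,j}$-measure greater than $1-\eps$ return to $K_j$ at least $N$ times, and the average of $\varphi$ over their first $N$ returns differs from $\int\varphi\,dm_{P,j}$ by less than $\eps$. This set is open, by Fatou's lemma.

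We show that it is dense. Start from any channel and perturb it so that its angles are pairwise distinct. For large primes $k$, the approximations above satisfy the assumptions of Theorem \ref{thm:rational}, since $a_1$ is even and occurs only once. So there are $k$-rational channels $P$, arbitrarily close to the given one and with $k$ arbitrarily large, which are ergodic in almost every direction.

For such a channel and almost every $\theta$, the collision map in direction $\theta$ is invertible and ergodic for a non-atomic measure, hence conservative, and its first return map to $K_j$ is ergodic. The averages of $\varphi$ therefore converge to the mean of $\varphi$ over the collisions in $K_j$ with direction in $G\theta$. The set $G\theta$ is a union of two cosets of $\frac{2\pi}k\Z$. So this mean is a quotient of two Riemann sums of mesh $2\pi/k$ for the integrals whose quotient is $\int\varphi\,dm_{P,j}$. For large $k$ the error is less than $\eps/2$, uniformly in $\theta$ and locally uniformly in $P$. Hence $P\in\mathcal O(j,\varphi,\eps)$.

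Intersect these sets over all $j$, all rational $\eps>0$, and all $\varphi$ in a countable dense subset of $C(K_j)$. The intersection is residual. For $P$ in it, almost every point of $K_j$ returns to $K_j$. Moreover, the constant $\int\varphi\,dm_{P,j}$ is an $L^1$-limit of Birkhoff averages of $\varphi$ under the first return map. So the conditional expectation of $\varphi$ on the invariant sets is constant, and the first return map is ergodic. The sets $K_j$ exhaust the phase space, so the collision map and the billiard flow are ergodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recurrent}]
The $m_{P,j}$-measure of the set of points which return to $K_j$ is a lower semicontinuous function of $P$. The billiard is recurrent if and only if this measure equals $1$ for every $j$. So the recurrent Lorentz gases form a $G_\delta$ set, and it remains to prove density.

Start from any Lorentz gas and perturb it so that no angle has the form $\pi/2^i$. For $k$ a large power of $2$, the approximations above satisfy the assumptions of Corollary \ref{cor:double}. It is thus enough to show that a polygon $P$ satisfying the conclusion of that corollary is recurrent in almost every direction. We recall the argument of Avila and Hubert \cite{AH}.

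Normalize areas to one, and rotate the surface $Y\in\M$ given by the corollary so that its cylinder is vertical. By Theorem \ref{thm:known}\eqref{it:CE}, for almost every $\theta$ there are times $s_i\to\infty$ with $g_{s_i}r_\theta M_P\to Y$. Hence $r_\theta M_P$ contains cylinders $C_i$ with area bounded below, whose core curves have horizontal component $o(e^{-s_i})$ and vertical component $\ell_i$ comparable to $e^{s_i}$. The duals of these curves lie in $p(V)$. So the displacement classes vanish on them, and each $C_i$ lifts to closed cylinders in the $\Lambda$-cover.

The width of $C_i$ is comparable to $e^{-s_i}$. For large $i$, at least half of the points of $C_i$ therefore stay in $C_i$ under the vertical flow for the time $\ell_i$, and their lifts come back within $o(1)$ of their starting points. The points for which this happens for infinitely many $i$ form a set of positive measure. Thus the set of points whose lifted orbit returns to some compact set at arbitrarily large times has positive measure. It is invariant, and the flow on $M_P$ is ergodic for almost every $\theta$ by \cite{KMS}. So it has full measure, and the flow on the cover is recurrent.
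\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} P.~Apisa, A.~Wright, \emph{High rank invariant subvarieties}, Ann. of Math. 198 (2023).

\bibitem{ABT} F.~Argentieri, P.~Berk, F.~Trujillo, \emph{Ergodicity of skew-products over typical IETs}, arXiv:2405.07645.

\bibitem{AEM} A.~Avila, A.~Eskin, M.~M\"oller, \emph{Symplectic and isometric $SL(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).

\bibitem{AF} A.~Avila, G.~Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007).

\bibitem{AGY} A.~Avila, S.~Gou\"ezel, J.-C.~Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem{AH} A.~Avila, P.~Hubert, \emph{Recurrence for the wind-tree model}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020).

\bibitem{AV} A.~Avila, M.~Viana, \emph{Simplicity of Lyapunov spectra: proof of the Zorich--Kontsevich conjecture}, Acta Math. 198 (2007).

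\bibitem{Ay} J.~Aygun, \emph{Counting geodesics on prime-order $k$-differentials}, preprint.

\bibitem{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, M.~M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. 6 (2019).

\bibitem{BTW} P.~Berk, F.~Trujillo, H.~Wu, \emph{Ergodic properties of infinite extension of symmetric interval exchange transformations}, J. \'Ec. polytech. Math. 12 (2025).

\bibitem{BEW} C.~Bonatti, A.~Eskin, A.~Wilkinson, \emph{Projective cocycles over $SL(2,\R)$ actions: measures invariant under the upper triangular group}, Ast\'erisque 415 (2020).

\bibitem{CE} J.~Chaika, A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).

\bibitem{CR} J.~Chaika, D.~Robertson, \emph{Ergodicity of skew products over linearly recurrent IETs}, J. Lond. Math. Soc. 100 (2019).

\bibitem{CM} D.~Chen, M.~M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

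\bibitem{CG} J.-P.~Conze, E.~Gutkin, \emph{On recurrence and ergodicity for geodesic flows on non-compact periodic polygonal surfaces}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem{EFW} A.~Eskin, S.~Filip, A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).

\bibitem{EM} A.~Eskin, M.~Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem{Fo} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem{Fou} C.~Fougeron, \emph{Diffusion rate of windtree models and Lyapunov exponents}, arXiv:1803.10717.

\bibitem{FH} K.~Fr\k{a}czek, P.~Hubert, \emph{Recurrence and non-ergodicity in generalized wind-tree models}, Math. Nachr. 291 (2018).

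\bibitem{FS} K.~Fr\k{a}czek, M.~Schmoll, \emph{On ergodicity of foliations on $\Z^d$-covers of half-translation surfaces and some applications to periodic systems of Eaton lenses}, Comm. Math. Phys. 362 (2018).

\bibitem{FU} K.~Fr\k{a}czek, C.~Ulcigrai, \emph{Non-ergodic $\Z$-periodic billiards and infinite translation surfaces}, Invent. Math. 197 (2014).

\bibitem{HS} M.~Hochman, P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem{HW} P.~Hubert, B.~Weiss, \emph{Ergodicity for infinite periodic translation surfaces}, Compos. Math. 149 (2013).

\bibitem{KV} V.~Kaimanovich, A.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem{KMS} S.~Kerckhoff, H.~Masur, J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem{La} E.~Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

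\bibitem{MT} A.~M\'alaga Sabogal, S.~Troubetzkoy, \emph{Ergodicity of the Ehrenfest wind-tree model}, C. R. Math. Acad. Sci. Paris 354 (2016).

\bibitem{MW} M.~Mirzakhani, A.~Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. 167 (2018).

\bibitem{RT} D.~Ralston, S.~Troubetzkoy, \emph{Ergodic infinite group extensions of geodesic flows on translation surfaces}, J. Mod. Dyn. 6 (2012).

\bibitem{Sh} P.~Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).

\bibitem{Ve} W.~Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

\bibitem{Wfield} A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).

\bibitem{Wcyl} A.~Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015).

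\end{thebibliography}
\end{document}
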